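\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{convention}{Convention}

\newcommand{\h}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cs}{cs}

\title{Systole Length and the Golden Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed or finite volume hyperbolic $3$-manifold triangulated by $t$ tetrahedra has systole length
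\[ R\geq \phi^{-2t-O(t/\log t)}, \]
where $\phi$ is the golden ratio. The base $\phi^2$ is optimal, and is the one conjectured by Goerner, Haraway, Hoffman and Trnkova. The proof rests on a determinant estimate, which also gives the asymptotic triangulation complexity of the Fibonacci lens spaces.

In dimensions $n\geq4$ we record a polynomial bound whose dependence on $n$ is explicit.
\end{abstract}

\maketitle

\section{Introduction}

By Mostow--Prasad rigidity, a triangulation of a finite volume hyperbolic manifold of dimension $n\geq3$ determines its geometry. It is natural to ask how extreme this geometry can be when there are only $t$ simplices. Scull \cite{Scull} showed that the length $R$ of a systole, that is, of a shortest closed geodesic, is at least $2^{-(nt)^{O(n^4t)}}$.

For $n\geq4$, Reznikov \cite{Reznikov} bounds $1/R$ by a power of the volume, and hence of $t$, with a constant depending on $n$. In dimension $3$ volume gives no control, and $R$ can be exponentially small in $t$. For closed $3$-manifolds an exponential lower bound follows from work of White \cite{White}. The best one we know of comes from Agol and Liu \cite{AgolLiu}, who show that the radius $r$ of a Margulis tube satisfies $\sinh^2r\leq27^{\ell}(9\ell^2+4\ell)$, where $\ell$ is the presentation length of the fundamental group. As $\ell\leq t+1$, this yields $R\geq27^{-t}/O(t^2)$.

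On the evidence of the census, Goerner, Haraway, Hoffman and Trnkova \cite{GHHT} recently conjectured that the least systole of an orientable manifold with at most $t$ ideal tetrahedra is asymptotic to $1.266\ldots\times\phi^{-2t}$, where $\phi=(1+\sqrt5)/2$. Our main theorem shows that this is the true exponential rate, for closed and cusped manifolds alike.

\begin{theorem}\label{Main}
If a closed or finite volume hyperbolic $3$-manifold is triangulated by $t\geq2$ tetrahedra, then its systole length satisfies
\[ R\geq\phi^{-2t-O(t/\log t)}. \]
For every large $t$ there are both closed and cusped examples with $R=O(\phi^{-2t})$.
\end{theorem}

\begin{remark}
A triangulation here is any gluing of simplices along their faces which is homeomorphic to the manifold once some vertices, called ideal, are removed. Simplicial, semi-ideal and ideal triangulations are all allowed, and they need not be geometric. The examples are not simplicial. We do not assume orientability.
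\end{remark}

We do not prove the full conjecture of \cite{GHHT}, nor a bound of the form $R\geq c\,\phi^{-2t}$. Our argument cuts a $3$-cycle into pieces and pays a constant factor for each large piece, and it does not remove the resulting error term.

The method also applies to lens spaces. Matveev and Pervova \cite{MP} showed that $L(p,q)$ needs at least $2\log_5p-1$ tetrahedra. For the Fibonacci lens spaces this is about $0.598$ times the conjectured value \cite{Anisov}. Lackenby and Purcell \cite{LP} determined the complexity of every lens space up to a universal factor.

\begin{corollary}\label{Lens}
If $L(p,q)$ is triangulated by $t\geq2$ tetrahedra, then $p\leq\phi^{t+O(t/\log t)}$. Hence the least number of tetrahedra in a triangulation of $L(F_{k+1},F_k)$ is $(1+o(1))k$, where $F_k$ is the $k$th Fibonacci number.
\end{corollary}

To cover the rest of the range of Scull's theorem we include the following. The polynomial shape of the bound and the strategy of proof are Reznikov's. We add only the dependence of the constant on $n$, and do not claim that the exponent is optimal.

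\begin{theorem}\label{High}
There is an absolute constant $c>0$ such that a closed or finite volume hyperbolic $n$-manifold $(n\geq4)$ triangulated by $t$ simplices has $R\geq c^n\,t^{-e_n}$. Here $e_n=\frac n{n-2}$ for even $n$ and $e_n=\frac{n+1}{n-3}$ for odd $n$.
\end{theorem}

\subsection{Sketch of the Paper}

In Section \ref{SecLinear} we bound the covolume of the lattice spanned by the face relations of a collection of tetrahedra. Hadamard's inequality, as used in \cite{MP}, costs $\sqrt5$ per relation, and we reduce this to $\phi$.

In Section \ref{SecCocycle} we deduce that a circle valued cocycle which is concentrated on $t$ tetrahedra has Chern--Simons invariant very close to a rational of denominator at most about $\phi^t$.

In Section \ref{SecTube} we apply this to the angle about a systole. The invariant is then a multiple of the rotation angle of the systole, which cannot be so well approximated if the surrounding tube is deep. The idea of straightening a complex and bounding a determinant comes from \cite{White,AgolLiu}. The idea that each triangle has only one essential piece is familiar from work of Delzant and Potyagailo \cite{DP}.

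Section \ref{SecRest} contains the examples and the proof of Theorem \ref{High}.

\begin{convention}
We write $\Phi=\phi^2$. The letter $C$ and all implied constants denote absolute constants.
\end{convention}

\section{Systems of Linear Relations}\label{SecLinear}

Let $X$ be a finite set of \emph{variables}, regarded as an orthonormal basis of $\R^X$. The covolume of a lattice is always taken in its own span.

\begin{defn}[System]
A \emph{system} is a finite set of tetrahedra whose oriented edges are labelled by elements of $\pm X$, with opposite labels on opposite orientations. The sum of the labels round a face is a \emph{relation}; we usually ignore its sign. Tetrahedra with a relation in common are \emph{adjacent}, and adjacency divides the system into \emph{components}.

A \emph{defect} is an odd real function $w$ on the relations which sums to zero over the boundary of each tetrahedron. We write $\hat L\subset\R^X\oplus\R$ for the group generated by the vectors $(v,w(v))$, where $v$ runs over the relations.
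\end{defn}

\begin{defn}[Separated]
A system is \emph{$K$-separated} if no integer combination of relations, with coefficients of absolute sum at most $K$, equals $x\pm y$ for distinct variables $x,y$, or equals $dx$ with $d\neq0$.
\end{defn}

\begin{proposition}\label{Covolume}
Let $K$ be large. Consider a $K$-separated system with at most $t$ tetrahedra and $\nu$ components, and a defect with $|w|\leq1/K$. If $\hat L$ is discrete, then
\[ \covol\hat L\leq\phi^{\rank\hat L}\exp O(\nu+t/\log K). \]
\end{proposition}

Fix such a system. By separation, each relation is either \emph{plain}, involving three distinct variables, or of the form $2x\pm y$. Modulo its relations, the labels of a tetrahedron are the differences of four points, which we use to describe it.

\begin{lemma}\label{Types}
Each tetrahedron has one of the following types, and has no repeated variables other than those shown:
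\begin{enumerate}
\item[I.] six distinct variables;
\item[II.] $\{0,a,b,a+b\}$;
\item[III.] $\{0,a,2a,a+b\}$;
\item[IV.] $\{0,a,2a,3a\}$;
\item[V.] $\{0,a,2a,4a\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By separation no small nonzero multiple of a label vanishes. So a repetition on adjacent edges gives a three term progression, and one on opposite edges gives a parallelogram. A parallelogram containing no progression is of type II, since equal diagonals would force $2a=0$ or $2b=0$. Given a progression, the labels are $a,a,2a,b,b+a,b-a$. A further repetition forces $b=\pm2a$, which is type IV, or else $b=\pm3a$ or $2b=\pm a$, which is type V.
\end{proof}

We write $[2a]$ for the label equivalent to $2a$, and so on. In type III we call the plain relation on $[2a],[b+a],[b-a]$ \emph{wide}, and the other two plain relations \emph{narrow}.

\begin{defn}[Flips and Companions]
By separation, two distinct plain relations share at most two variables, and if they share two then they have the form $a+b-c$ and $a-b-z$. In that case each is a \emph{flip} of the other. Flips generate an equivalence relation on plain relations, whose equivalence classes we call \emph{classes}. In types IV and V, the relation $2a-[2a]$ is called a \emph{companion} of the plain relation $a+[2a]-[3a]$, and of its class.
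\end{defn}

The plain relations of a tetrahedron of type II, IV or V lie in one class, and so do the two narrow relations in type III. Every variable of a tetrahedron occurs in one of its plain relations. As the four faces sum to zero, the relations of a tetrahedron are generated by its plain relations and its companion, if it has one.

Put $\ell=\lfloor\epsilon_0\log K\rfloor$, where $\epsilon_0$ is a small absolute constant. A class is \emph{small} if it has at most $\ell$ relations, and \emph{large} otherwise.

\begin{lemma}\label{OneCompanion}
A small class has at most one companion.
\end{lemma}

\begin{proof}
Let $2a-[2a]$ be a companion, and follow a path of flips from $a+[2a]-[3a]$. The variables of each relation on the path are equivalent to pairwise coprime multiples of $a$, by combinations of size at most $C^\ell$. Suppose the path ends at a relation with companion $2x-y$, where $x\equiv ka$ and $y\equiv k'a$. Separation gives $k'=2k$, so $k=\pm1$. Separation then gives $(x,y)=\pm(a,[2a])$.
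\end{proof}

For a set $U$ of relations, let $\var(u)$ be the squared distance from $u\in\R^X$ to the span of $U$. It decreases as $U$ grows, and it is the maximum of $\beta(u)^2/|\beta|^2$ over the nonzero \emph{solutions} $\beta\in U^\perp$. When discussing a solution we write $a$ for $\beta(a)$. For a plain relation $\rho\in U$, let $\Sigma_\rho$ be the restriction of the quadratic form $\var$ to the plane orthogonal to $\rho$ in the span of its three variables. Its trace is the sum of $\var$ over these variables.

Suppose that $U$ contains the relations of a tetrahedron. In type I we have $\var(x)\leq\frac12$ and $\var(x\pm y)\leq\frac32$ for distinct variables $x,y$ of the tetrahedron. In types II--V, solutions have $|\beta|^2$ at least
\begin{equation}\label{Norms}
3a^2+3b^2,\qquad 7a^2+3b^2,\qquad 14a^2,\qquad 30a^2
\end{equation}
respectively. It follows that every plain face $\rho$ of the tetrahedron satisfies
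\begin{equation}\label{Trace}
\tr\Sigma_\rho\leq 32/21,
\end{equation}
the worst case being a wide relation.

\begin{lemma}\label{Tame}
Suppose that each variable of a plain relation $\rho\in U$ occurs in another plain relation of $U$. Then either $\Sigma_\rho\leq\frac34I$, or else $\Sigma_\rho\leq\frac{10}{13}I$ and $\det\Sigma_\rho\leq\frac14$.
\end{lemma}

\begin{proof}
Write $\rho=a+b+c$. We compare $|\beta|^2$ with $S=a^2+b^2+c^2$ for a solution $\beta$.

Suppose first that $U$ contains no flip of $\rho$. We may assume that $|a|,|b|\geq|c|$. There are relations $a+u$ and $b+u'$ in $U$, with $u,u'$ supported away from $\rho$. We have $|u|^2=|u'|^2=2$, and $|\langle u,u'\rangle|\leq1$ by separation. So the variables outside $\rho$ contribute to $|\beta|^2$ at least
\[ \min\left\{\tfrac12(a^2+b^2),\ \tfrac23(a^2+b^2-|ab|)\right\}=S/3. \]
This gives the first alternative.

Now suppose that $U$ contains the flip $a-b-z$. Then $S=\frac12z^2+\frac32c^2$. Let $\sigma\neq\rho$ be a plain relation of $U$ containing $c$. It does not contain two of $a,b,z$. Indeed it would then be a flip of $\rho$, giving say $c-a\equiv\pm(a-b)$, and hence $3a\equiv0$ or $c\equiv b$. If $\sigma$ contains none of them, then $|\beta|^2\geq S+z^2+\frac12c^2$. If it contains one, then its third variable takes the value $y=c\pm z$ or $y=(3c\pm z)/2$ up to sign, and $|\beta|^2\geq S+z^2+y^2$. Each of these quadratic forms in $(z,c)$ is at least $\frac{13}{10}S$, and their determinants relative to $S$ are $4$, $7$ and $8$.
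\end{proof}

\begin{defn}[Run]
Let $x,y$ be variables occurring in $U$. A \emph{run} from $x,y$ is a sequence $\rho_1,\dots,\rho_k,\mu$ of relations such that:
\begin{itemize}
\item $\rho_1$ is plain and contains $x,y$, and each $\rho_{i+1}$ is a flip of $\rho_i$;
\item each $\rho_i$ has one \emph{new} variable, occurring neither in $U$ nor earlier in the run;
\item $\mu$ is a companion of $\rho_k$.
\end{itemize}
We also allow $k=0$, in which case $\mu$ is a companion with variables $x,y$. The \emph{cost} of the run is the Gram determinant of its relations, after projection orthogonally to $U$.
\end{defn}

\begin{lemma}\label{Run}
The cost of a run is at most $1.45\,\Phi^{k+1}$ in each of the following cases.
\begin{enumerate}
\item The variables $x,y$ lie in a relation $\rho_0$ satisfying the hypothesis of Lemma \ref{Tame}.
\item The relation $\rho_1$ is wide, the corresponding narrow relations lie in $U$, and $\{x,y\}=\{[b+a],[b-a]\}$.
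\end{enumerate}
\end{lemma}

\begin{proof}
The run is a system of $k+1$ equations in $k+2$ variables. Its maximal minors are, up to sign, the entries of its primitive integer solution $h$. Let $\Gamma$ be the matrix of $\var$ on $x,y$. By the Cauchy--Binet formula the cost is
\begin{equation}\label{Cost}
\var\big(h(y)x-h(x)y\big)+\det\Gamma\sum_{z\text{ new}}h(z)^2 .
\end{equation}
In case (1), extend $h$ to a solution of $\rho_0$. On $\rho_k$ the values of $|h|$ are $1,2,3$. A flip keeps two values and replaces the third by their sum or difference. So the values on $\rho_{k-i}$, in increasing order, are at most $F_{i+2},F_{i+3},F_{i+4}$.

In case (1), let $T$ be the sum of $h^2$ over the variables of $\rho_0$, and $H$ its sum over the variables of $\rho_0,\dots,\rho_k$. By Binet's formula,
\begin{align*}
T&\leq F_{k+2}^2+F_{k+3}^2+F_{k+4}^2=4F_{k+3}^2-2(-1)^k\leq5.55\,\Phi^{k+1},\\
H&\leq F_2^2+\dots+F_{k+4}^2=F_{k+4}F_{k+5}-1\leq5.81\,\Phi^{k+1}.
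\end{align*}
The component of $h(y)x-h(x)y$ orthogonal to $\rho_0$ has squared length $T/3$, and $\det\Gamma=\frac13\det\Sigma_{\rho_0}$. So \eqref{Cost} is at most $\frac13\big((\lambda-\delta)T+\delta H\big)$, where $(\lambda,\delta)$ is $(\frac34,\frac9{16})$ or $(\frac{10}{13},\frac14)$. This is less than $1.445\,\Phi^{k+1}$.

In case (2) the narrow relations give $|\beta|^2\geq3(a^2+b^2)=\frac32(x^2+y^2)$, so $\Gamma\leq\frac23I$. Here $h(x)^2+h(y)^2\leq F_{2k+5}\leq5\Phi^k$, and the sum of $h^2$ over the run is at most $5.81\,\Phi^k$. So \eqref{Cost} is at most $(\frac29\cdot5+\frac49\cdot5.81)\Phi^k<1.42\,\Phi^{k+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Covolume}]
We first treat the case $w=0$. Choose one tetrahedron in each component and one relation in each large class, and call their variables \emph{seeds}. There are $O(\nu+t/\ell)$ seeds. Rescale each seed to have length $\frac12$. This changes the covolume by a factor of at most $2$ per seed. It can only decrease lengths and Gram determinants, so the bounds above remain valid.

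We add relations in \emph{moves} to a set $U$, initially empty. A relation in the lattice generated by $U$ may be added for free. A variable is \emph{seen} if it is a seed or occurs in $U$, and is \emph{new} otherwise. Put $\kappa=1.45$ and
\[ \Psi=\covol(\Z U)^2\,\Phi^{-\rank U}\,\kappa^{\#\text{seen}-\rank U}. \]
The \emph{cost} of a move is the factor by which it multiplies $\covol(\Z U)^2$. Adding a relation in the span of $U$ costs at most $1$. Adding relations which are independent modulo $U$ costs their Gram determinant after projection orthogonally to $U$. A move which raises the rank by $i$ and introduces $j$ variables does not increase $\Psi$ if it costs at most $\Phi^i\kappa^{i-j}$.

\emph{The moves.} We maintain the inequalities
\begin{equation}\label{Inv}
\var(x)\leq1/\phi,\qquad\var(x\pm y)\leq\phi\qquad\text{for distinct seen variables }x,y.
\end{equation}
They hold for the seeds. If $y$ is seen and $x$ is new then $\var(x\pm y)\leq1+1/\phi=\phi$. So after a move we need only check \eqref{Inv} among the variables it has just introduced. None of the following moves increases $\Psi$.

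(a) \emph{Add a plain relation with no new variable.} The cost is at most $3<\Phi\kappa$ if the rank rises.

(b) \emph{Add a plain relation with one new variable $x$.} By \eqref{Inv} we can subtract a real combination of $U$ from it to obtain a vector $u$ with $|u|^2\leq1+\phi=\Phi$ and, up to sign, $\langle u,x\rangle=1$. So the cost is at most $\Phi$, and afterwards $\var(x)\leq|x-u/\Phi|^2\leq1-1/\Phi=1/\phi$.

(c) \emph{Add relations $x+y-a$ and $x-y-b$, with $x,y$ new and $a,b$ seen.} The cost is at most $(2+1/\phi)^2=\Phi^2$. Afterwards $\var(x),\var(y)\leq\frac13$ and $\var(x\pm y)\leq1$.

(d) \emph{Add the relations of a tetrahedron which shares a face relation $v$ with a tetrahedron whose relations all lie in $U$, and whose other three edges carry distinct new variables.} The rank rises by $2$. Two of the added relations have projected Gram matrix $\left(\begin{smallmatrix}2&-1\\-1&2\end{smallmatrix}\right)+\Gamma$, where $\Gamma$ is the matrix of $\var$ on two consecutive labels of the face. If $v$ is plain, then by \eqref{Trace} the cost is
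\[ 3+\tr\Sigma_v+\tfrac13\det\Sigma_v\leq3\left(1+\tfrac{16}{63}\right)^2<4.72<\Phi^2/\kappa. \]
If $v=2a-[2a]$, the cost is $3+6\var(a)\leq4.2$. The tetrahedron has type I or III, and \eqref{Inv} follows from the values given at \eqref{Norms}.

(e) \emph{Add a run as in Lemma \ref{Run}.} If the rank rises by $k+1$, the cost is at most $\kappa\Phi^{k+1}$. Otherwise it is at most that of $k$ moves (b). In either case \eqref{Inv} persists as in (b).

\emph{The order of the moves.} Add the plain relations of the chosen tetrahedra, and the chosen relations, by (a). Add the rest of their classes by (a) and (b), and then add the companions of these classes. The variables of a class span at most two dimensions modulo the class. So only $O(1)$ companions per class raise the rank, each at bounded cost. At this point $\log\Psi\leq O(\nu+t/\ell)$, and all remaining classes are small.

We continue in rounds. At the start of each round, $U$ consists of whole classes, their companions, and relations generated by these. In particular every seen variable occurs in a plain relation of $U$. Call a tetrahedron \emph{complete} if its plain relations, and hence all its relations, lie in $U$. If some tetrahedron is incomplete, choose an incomplete $\Delta$ which shares a relation $v$ with a complete one.

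Suppose that $\Delta$ has type II, IV or V. Its class is not in $U$, so $v$ is not plain and the type is IV or V. Add the plain relations of $\Delta$. Moves (a) and (b) suffice unless $v=2[2a]-[4a]$ and both $a$ and $[3a]$ are new, and then (c) applies. The companion of $\Delta$ is now in the lattice, and by Lemma \ref{OneCompanion} its class has no other. Finish the class by (a) and (b).

Suppose that $\Delta$ has type I or III. Add its plain relations. Use (d) if it applies, use (c) if $v$ is wide and $a,b$ are both new, and otherwise use (a) and (b). Now finish, one at a time, the classes which have been started. For a class without a companion use (a) and (b). For a class with one, take a shortest path of flips $\rho_0,\dots,\rho_k$ from $U$ to a relation having that companion. Then $\rho_0$ is a face of $\Delta$. We add this path and the companion as follows, and afterwards finish the class by (a) and (b).
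\begin{itemize}
\item Suppose that some $\rho_i$ with $i\geq1$ has no new variable when its turn comes. Take the last such $i$, and add $\rho_1,\dots,\rho_i$ by (a) and (b). Two variables of $\rho_i$ lie in $\rho_{i-1}$, and the third was already seen. So Lemma \ref{Run}(1) applies to the rest of the path.
\item Otherwise the whole path after $\rho_0$ is a run. Each variable of $\rho_0$ lies in another plain face of $\Delta$, except for $[2a]$ when $\rho_0$ is wide. So Lemma \ref{Run}(1) applies unless $\rho_0$ is wide and $[2a]$ was new at the start of the round.
\item In that last case $v$ is narrow, so both narrow relations were already in $U$, and $\rho_0$ is the only plain relation added so far in this round. Instead of adding $\rho_0$ by (b), we make it the first relation of the run and apply Lemma \ref{Run}(2).
\end{itemize}
Eventually all tetrahedra are complete. Since the rank is at most the number of seen variables, the bound on $\Psi$ proves the proposition for $w=0$.

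\emph{The defect.} In general, perform the same moves with the vectors $(v,w(v))$, taking ranks and covolumes in $\R^X\oplus\R$. The rank now exceeds the number of seen variables by at most one. Each cost above was bounded by the Gram determinant of at most $\ell+1$ vectors of bounded length, each being an added relation minus a real combination of $U$.

The coefficients of these combinations have bounded absolute sum. Indeed, apart from \eqref{Inv}, each estimate uses only a bounded number of relations of $U$. The combinations witnessing \eqref{Inv} come either from a bounded number of relations or from the recursion in (b), which turns a bound $B$ on the sum into $(1+B)/\Phi$. So the last coordinates of our vectors are $O(1/K)$, and they increase each Gram determinant by at most $C^\ell/K^2\leq1/K$. Over the $O(t)$ moves this contributes a factor $\exp O(t/K)$.
\end{proof}

\section{Cocycles and Chern--Simons Invariants}\label{SecCocycle}

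Let $\T=\R/\Z$, and write $\|\cdot\|$ for the distance to $0$ in $\T$. Let $Y$ be obtained from oriented tetrahedra, possibly infinitely many, by gluing their faces in pairs by orientation reversing maps. Let $\vartheta$ be a $\T$-valued $1$-cocycle on $Y$.

\begin{defn}[Concentrated]
Let $0<\epsilon<\frac13$, and call an edge $e$ \emph{long} if $\|\vartheta(e)\|>\epsilon$. We say that $\vartheta$ is \emph{$(t,\epsilon)$-concentrated} if:
\begin{enumerate}
\item only finitely many tetrahedra have a long edge;
\item at most $t$ tetrahedra, and at most $2t$ faces, have all their edges long;
\item the sum of $\min_{e\subset f}\|\vartheta(e)\|$, over the faces $f$ with some but not all edges long, is at most $4t\epsilon$.
\end{enumerate}
\end{defn}

We use cochains on ordered simplices, with the usual cup product. For a tetrahedron $\Delta$, let $[\Delta]$ be the signed sum of its $24$ orderings. Then $[Y]=\sum[\Delta]$ is a cycle, representing $24$ times the fundamental class.

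\begin{defn}[Chern--Simons Invariant]
Let $\tilde\vartheta$ be a real lift of $\vartheta$ which is the lift nearest to $0$ on every edge that is not long. Then $\delta\tilde\vartheta$ is a finitely supported integer cocycle, and we put
\[ \cs(\vartheta)=\langle\delta\tilde\vartheta\cup\tilde\vartheta,[Y]\rangle\in\T. \]
\end{defn}

Changing the lift on finitely many edges changes the pairing by an integer. Hence $\cs(\vartheta)$ is well defined, and $\cs(m\vartheta)=m^2\cs(\vartheta)$ when $m\epsilon<\frac13$.

To compare nearby cochains we use a simplicial form of the product of Cheeger and Simons \cite{CS}. Let $\tilde\theta$ be a real $1$-cochain with $\delta\tilde\theta=\chi+\omega$, where $\chi$ is an integer cocycle. For a $3$-cycle $Z$ put
\[ Q(Z)=\langle\chi\cup\tilde\theta-\tilde\theta\cup\omega,Z\rangle. \]
Suppose that $Z$ or $\tilde\theta$ is finitely supported, and that $\delta\xi=-\omega$. Since $\langle\delta(\tilde\theta\cup\xi),Z\rangle=0$, we have
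\begin{equation}\label{Parts}
Q(Z)=\langle\chi\cup(\tilde\theta+\xi),Z\rangle+\langle\omega\cup\xi,Z\rangle,\qquad\delta(\tilde\theta+\xi)=\chi.
\end{equation}

\begin{theorem}\label{Rational}
There is a function $\Pi=\Pi(t)=\phi^{t+O(t/\log t)}$ with the following property. If $\vartheta$ is $(t,\epsilon)$-concentrated and $\epsilon\leq1/\Pi$, then $\|q\cs(\vartheta)\|\leq\Pi\epsilon^2$ for some integer $1\leq q\leq\Pi$.
\end{theorem}

\begin{proof}
We may assume that $t$ is large. Put $K=\lfloor t^{1/4}\rfloor$, $N=(3K)!$ and $\tau_j=(Nt^5)^{j+1}\epsilon$ for $0\leq j\leq K$. The quantities $N^K$ and $\tau_K/\epsilon$ are at most $\exp O(\sqrt t\log t)$, so they will be absorbed into $\Pi$.

\emph{Step 1: choosing a scale.} List the values of $\vartheta$ on the twelve oriented edges of each tetrahedron whose edges are all long, together with $13t$ copies of $0$. The list has at most $25t$ entries. At level $j$, join entries $a,b$ if $\|N^j(a-b)\|\leq\tau_j$, and call the resulting connected sets \emph{clusters}. Clusters grow with $j$.

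Say that an entry \emph{moves} at level $j$ if its cluster at least doubles in size on passing to level $j+1$. Each entry moves at most $\log_2(25t)$ times, and the copies of $0$ never move. So we can fix $j<K$ at which only $O(t^{3/4}\log t)$ entries move. Put $m=N^j$ and $\tau=\tau_j$.

Suppose that $a,b$ do not move and lie in different clusters of level $j$. Each of these clusters is more than half of the next cluster containing it, so $a,b$ also lie in different clusters of level $j+1$. Hence
\begin{equation}\label{Gap}
\|dm(a-b)\|>\tau_{j+1}/N=t^5\tau\qquad(1\leq d\leq3K).
\end{equation}

\emph{Step 2: rounding.} Call an edge \emph{short} if $\|m\vartheta(e)\|\leq25t\tau$. Every edge which is not long is short. Consider the following closed arcs in $\T$, together with their negatives.
\begin{itemize}
\item The arc of radius $25t\tau$ about $0$, and the arc of radius $\tau$ about $ma$ for each entry $a$.
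\item For each face with a long edge and a short edge, one further arc. Choose a short edge $e$ of the face minimising $\|\vartheta(e)\|$. Take the arc of length $\|m\vartheta(e)\|$ joining the values of $m\vartheta$ on the other two edges, oriented away from their common vertex.
\end{itemize}
By concentration there are finitely many arcs, of total length $O(t^2\tau)$. Collapse each component of their union to its midpoint, fixing all other points of $\T$. Applying this odd map to $m\vartheta$ gives a cochain $\theta$, whose values we call \emph{labels}. Entries in one cluster receive the same label. A short edge has label $0$, and in any face containing it the other two edges have equal labels.

Let $\tilde\theta$ be the lift of $\theta$ to $(-\frac12,\frac12]$, which is finitely supported. Let $\omega$ be the lift of $\delta\theta$ nearest to $0$, and put $\chi=\delta\tilde\theta-\omega$. Then $\omega$ is a cocycle of size $O(t^2\tau)$, supported on at most $2t$ faces. Put $\eta=t^4\tau$. Applying \eqref{Parts}, with $\xi$ the small lift of $m\vartheta-\theta$, gives
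\begin{equation}\label{Round}
Q([Y])=m^2\cs(\vartheta)+O(t\eta^2)\pmod1.
\end{equation}

\emph{Step 3: passing to finite cycles.} From now on we identify ordered simplices which have the same labels. The cochains defining $Q$ depend only on the labels. If $\Delta$ has a short edge, then swapping the ends of that edge preserves all labels, so $[\Delta]=0$. Discard these tetrahedra. At most $t$ remain, and their sum is a cycle.

If a face is preserved by a transposition, then it has labels $0,x,-x$. All other faces of the remaining tetrahedra must cancel in pairs. Fix such a pairing. It divides the tetrahedra into connected \emph{pieces}, each of which is a cycle.

Introduce a variable for each pair $\pm x$ of nonzero labels. Each face gives a relation $v\in\Z^X$, in which the label $0$ contributes nothing. If $\frac12$ is a label, we also include twice its variable as a relation, with $\omega=0$. The relations of a piece with $k$ tetrahedra have rank at most $k+2$. Indeed, apart from this extra relation, they form a flow on a connected graph with $k$ vertices and at most $2k$ edges.

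For a union $Z$ of pieces, let $L$ be the lattice generated by its relations, and let $\hat L$ be generated by the vectors $(v,\omega(v)/\eta)$. These vectors have length less than $4$. Modulo $1$, the number $\omega(v)$ is the value of $v$ on the labels. So the kernel of $\hat L\to L$ lies in $0\oplus\eta^{-1}\Z$, and $\hat L$ is discrete.

\emph{Step 4: covolumes.} Call a piece \emph{small} if it has at most $\frac14\log K$ tetrahedra. If $Z$ is a small piece with $k$ tetrahedra, then $\covol\hat L\leq4^{k+3}\leq K$.

Now let $Z$ be the union of all the other pieces. There are $O(t/\log t)$ of these, so $\rank\hat L\leq t+O(t/\log t)$. Call a tetrahedron of $Z$ \emph{regular} if none of its entries moves. All but $O(t^{3/4}\log t)$ are regular, so the regular tetrahedra have $O(t/\log t)$ components.

Their entries are not in the cluster of $0$, since they have no short edges. By \eqref{Gap}, their labels satisfy $\|x\pm y\|>\frac12t^5\tau$ for distinct variables, and $\|dx\|>\frac12t^5\tau$ for $1\leq d\leq3K$. A combination of relations of size at most $K$ takes a value of size $O(Kt^2\tau)$ on the labels. So the regular tetrahedra form a $K$-separated system, with defect $|\omega/\eta|\leq1/K$. Apply Proposition \ref{Covolume}, and then add the remaining relations, each of which multiplies the covolume by at most $4$. We obtain
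\[ \covol\hat L\leq P:=\phi^{t+O(t/\log t)}. \]

\emph{Step 5: denominators.} Let $Z$ be either of the cycles in Step 4, and let $P_Z\in\{K,P\}$ be the corresponding bound. Taking $\Pi$ large enough, we have $\eta<1/P_Z$. Then $\hat L\to L$ is injective, since otherwise $\covol\hat L\geq\eta^{-1}\covol L\geq\eta^{-1}$. So there is a vector $\xi$ in the span of $L$ with $\langle\xi,v\rangle=-\omega(v)$ for all relations $v$, and
\[ \covol\hat L=\covol L\cdot\sqrt{1+|\xi|^2/\eta^2}. \]
Let $D_Z$ be the order of the torsion subgroup of $\Z^X/L$. Since $D_Z\leq\covol L$, we have $D_Z\leq P_Z$ and $D_Z|\xi|\leq P_Z\eta$.

Regard $\xi$ as a cochain, so that $\delta\xi=-\omega$, and apply \eqref{Parts}. The first term is the value of $\tilde\theta+\xi$ on the integer $1$-chain $Z\cap\chi$. Every real functional on $\Z^X/L$ is a cocycle, and it vanishes on this chain because $\chi$ is a real coboundary. So the chain represents a torsion element of $\Z^X/L$. Modulo $1$, the cochain $\tilde\theta+\xi$ is a homomorphism on this group, so the first term lies in $D_Z^{-1}\Z$. The second term is $O(t\eta|\xi|)$. Therefore
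\[ \|D_Z\,Q(Z)\|=O(tP_Z\eta^2). \]

For a small piece, $D_Z$ divides $N$. Let $D$ be the value of $D_Z$ for the union of the other pieces. Summing over all pieces and using \eqref{Round} gives
\[ \|m^2ND\cs(\vartheta)\|=O(t^2KNP\eta^2). \]
The theorem follows with $q=m^2ND$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Lens}]
Let $Y$ be the triangulation, and let $\vartheta$ be a cocycle with values in $\frac1p\Z/\Z$ which generates $H^1(Y;\T)$. It is $(t,\epsilon)$-concentrated for all small $\epsilon$. Letting $\epsilon\to0$ in Theorem \ref{Rational} shows that $\cs(\vartheta)$ has order at most $\Pi$. But $\cs(\vartheta)$ is $\pm24$ times the self-linking number of a generator of $H_1(Y)$, and that number has order $p$. So $p\leq24\Pi$. The layered triangulation of $L(F_{k+1},F_k)$ has at most $k$ tetrahedra \cite{JR}, which gives the second statement.
\end{proof}

\section{Tubes about Systoles}\label{SecTube}

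Let $M$ be a finite volume hyperbolic $n$-manifold triangulated by $t$ simplices. Let $\gamma$ be a systole, of length $R$, and let $2r\geq0$ be the least distance between two distinct lifts of $\gamma$ to $\h^n$. We also write $\gamma$ for a corresponding deck transformation.

We straighten the triangulation in the standard way. In its universal cover, send the ideal vertices to the corresponding parabolic fixed points, and send the other vertices equivariantly to points off the lifts of $\gamma$. Represent these points equivariantly by vectors in the closed future light cone, and extend linearly over simplices. Call the resulting map $F$. Horoballs are convex, so the linear homotopy from $F$ to the identity keeps small neighbourhoods of ideal vertices far out in the cusps. Hence $F$ has degree one over every point of $M$, and in particular it is onto.

A straight simplex has volume at most $\pi/(n-1)!$, by \cite[Section 6.1]{Thurston}. The open $r$-tube about $\gamma$ is embedded, and has volume $R\,\Omega\sinh^{n-1}r$, where $\Omega\geq2^{n-1}/(n-1)!$ is the volume of the unit ball in $\R^{n-1}$. Therefore
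\begin{equation}\label{Volume}
R\,(2\sinh r)^{n-1}\leq\pi t.
\end{equation}

The next lemma is a form of the classical Zassenhaus argument. We include the proof to show that the constant does not depend on $n$.

\begin{lemma}\label{Zassenhaus}
If $k\geq1$, and $\gamma^k$ preserves orientation and has all its rotation angles at most $s$, then $\max(kR,s)\geq e^{-r}/40$.
\end{lemma}

\begin{proof}
Suppose not. Take two lifts of $\gamma$ at distance $2r$, and let $g,h$ be the conjugates of $\gamma^k$ having them as axes. Each point of $\h^n$ determines an operator norm on $\mathfrak{so}(n,1)$ and $O(n,1)$. At a point of its axis, $g$ has a logarithm of norm at most $\max(kR,s)$. A translation of length $r$ acts on $\mathfrak{so}(n,1)$ with eigenvalues $e^r,1,e^{-r}$, and the eigenprojections have norm at most $1$. So at the midpoint between the axes, $g$ and $h$ have logarithms of norm at most $3/40$, and lie within $1/10$ of the identity.

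Put $h_0=h$ and $h_{i+1}=gh_ig^{-1}h_i^{-1}$. Then $\|h_{i+1}-I\|\leq\frac13\|h_i-I\|$, so some $h_i$ is trivial by discreteness. If $h_{i+1}$ preserves the axis of $g$, then so does the loxodromic $h_ig^{-1}h_i^{-1}$, and hence so does $h_i$. Thus $h$ preserves the axis of $g$, a contradiction.
\end{proof}

\begin{corollary}\label{Radius}
With $\mu=\lfloor(n-1)/2\rfloor$, we have $R\geq(Ce^r)^{-\mu-1}$.
\end{corollary}

\begin{proof}
Put $B=\lceil80\pi e^r\rceil$. By Dirichlet's theorem there is $k\leq B^\mu$ such that the $\mu$ rotation angles of $\gamma^{2k}$ are less than $2\pi/B$. Lemma \ref{Zassenhaus} gives $2B^\mu R\geq e^{-r}/40$.
\end{proof}

Now let $n=3$. Suppose that $r$ is large and that $\gamma$ preserves orientation, with rotation angle $2\pi\alpha$. Let $Y$ be the cover of the triangulation corresponding to $\langle\gamma\rangle$. It is orientable. Let $\varphi$ be the $\T$-valued angle about the axis of $\gamma$. The formula $\vartheta(xy)=\varphi(F(y))-\varphi(F(x))$ defines a cocycle on $Y$.

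\begin{lemma}\label{Concentration}
The cocycle $\vartheta$ is $(t,\epsilon)$-concentrated with $\epsilon=Ce^{-r}$.
\end{lemma}

\begin{proof}
Fix a straightened lift of each simplex of $M$. The simplices of $Y$ above it correspond to the lifts $\Lambda$ of $\gamma$, with $\vartheta$ measuring angles about $\Lambda$.

Let $\varrho$ be the distance to $\Lambda$. Then $|d\varphi|=1/(2\pi\sinh\varrho)$, and $(\sinh\varrho)''\geq\sinh\varrho$ along geodesics. So on a geodesic arc whose least distance to $\Lambda$ is $d\geq1$,
\begin{equation}\label{Convex}
\sinh\varrho\geq\sinh d\cosh s,
\end{equation}
where $s$ is the distance from the nearest point. Such an arc therefore subtends an angle $O(e^{-d})$. For suitable $C$, an edge which is long for $\Lambda$ must meet the $(r-1)$-neighbourhood of $\Lambda$. An edge meets only finitely many of these neighbourhoods, since its ideal ends run into cusps. This proves condition (1).

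Consider a face. If two of its vertices coincide, it contributes nothing to conditions (2) and (3). Otherwise choose a point $o$ within distance $1$ of all three sides, and put $d_\Lambda=d(o,\Lambda)$. At most one lift has $d_\Lambda<r$.

For any other lift, the $(d_\Lambda-2)$-neighbourhood of $\Lambda$ lies in a half-space at distance $2$ from $o$. This half-space contains no side of the face, so it contains at most one vertex. The side joining the other two vertices misses the half-space, and so subtends an angle $O(e^{-d_\Lambda})$. For suitable $C$ this side is not long. So each of the $2t$ faces has all its edges long for at most one lift, and the same follows for each tetrahedron. This proves condition (2).

Finally, suppose that $d_\Lambda\geq r$ and that some side is long. Then one of the three geodesics from $o$ to the vertices enters the $(r-1)$-neighbourhood of $\Lambda$, say first at distance $s_\Lambda$ from $o$. By \eqref{Convex}, $e^{-d_\Lambda}=O(e^{-r-s_\Lambda})$. On each of the three geodesics, the numbers $s_\Lambda$ for distinct lifts differ by at least $2$. So these lifts contribute $O(e^{-r})$ in total to the sum in condition (3), which is at most $\epsilon$ for suitable $C$. The remaining lift contributes at most $\epsilon$. Summing over the $2t$ faces proves condition (3).
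\end{proof}

\begin{lemma}\label{Angle}
We have $\cs(\vartheta)=\pm24\alpha$.
\end{lemma}

\begin{proof}
Let $V$ be the quotient by $\langle\gamma\rangle$ of $\h^3\cup\partial\h^3$ with the two ends of the axis removed. It is a solid torus with core $\gamma$, and $F$ induces a map $Y\to V$. Let $u$ be an integer cocycle pulled back from a generator of $H^1(V)$, taking the value $1$ on $\gamma$. Since $\varphi\circ\gamma=\varphi+\alpha$, the lift $\tilde\vartheta$ differs from $\alpha u$ by a real coboundary and an integer cochain. As $\chi=\delta\tilde\vartheta$ is a finitely supported integer cocycle, we get $\cs(\vartheta)=\alpha\langle\chi\cup u,[Y]\rangle$.

Let $Y_0$ be the union of the tetrahedra with no long edge. Each of these is mapped into an open half-space whose boundary contains the axis. So $F(Y_0)$ misses $\gamma$, and on $Y_0$ the cochain $\tilde\vartheta$ is given by integrating $d\varphi$. Thus $\chi$ represents the pullback to $H^2(Y,Y_0;\R)$ of the Thom class in $H^2(V,V-\gamma;\R)$. The product of the Thom class with a generator of $H^1(V)$ is the orientation class in $H^3(V,V-\gamma)$, up to sign. Since $F$ has degree one, $\langle\chi\cup u,[Y]\rangle=\pm24$.
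\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{Main}]
By Corollary \ref{Radius} we have $R\geq(Ce^r)^{-2}$. So it suffices to show that $e^r=O(t\,\Pi)$, and we may assume that $r$ is large. By \eqref{Volume}, $R=O(te^{-2r})$.

If $\gamma$ reverses orientation, then $\gamma^2$ has no rotation. Lemma \ref{Zassenhaus} gives $e^{-r}=O(R)$, and so $e^r=O(t)$.

Otherwise take $\epsilon=Ce^{-r}$ as in Lemma \ref{Concentration}. If $\epsilon>1/\Pi$ we are done. If not, Theorem \ref{Rational} and Lemma \ref{Angle} give an integer $1\leq k\leq24\Pi$ with $\|k\alpha\|\leq\Pi\epsilon^2$. Both the rotation angle and the translation length of $\gamma^k$ are then $O(t\,\Pi e^{-2r})$. By Lemma \ref{Zassenhaus} one of them is at least $e^{-r}/40$, so $e^r=O(t\,\Pi)$.
\end{proof}

\section{Sharpness and the Higher Dimensional Case}\label{SecRest}

The examples for Theorem \ref{Main} are the familiar Fibonacci fillings.

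\begin{proof}[Proof of the upper bound in Theorem \ref{Main}]
Fix a triangulation of the figure eight knot exterior with exactly two boundary triangles. There is a layered solid torus with $k$ tetrahedra whose meridian meets the three boundary edges in $F_{k+1}$, $F_{k+2}$ and $F_{k+3}$ points \cite{JR}. Attaching it gives a closed manifold with $t=k+O(1)$ tetrahedra. This manifold is the Dehn filling along a slope whose normalised length $\lambda$ is at least a constant times $\phi^k$. For large $k$ it is hyperbolic \cite{Thurston}, and the core of the filling is a geodesic of length $(2\pi+o(1))/\lambda^2$ by \cite{NZ}. So $R=O(\phi^{-2t})$.

The same argument applies to the fillings of one cusp of the census manifold \texttt{m125} along the slopes $(F_t,F_{t+1})$. These are cusped, and have ideal triangulations with $t$ tetrahedra \cite[Section 1.1]{GHHT}.
\end{proof}

For $n\geq4$ the volume of the tube grows as its core shrinks, and the first half of Section \ref{SecTube} is all that we need.

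\begin{proof}[Proof of Theorem \ref{High}]
If $r\leq1$, then Corollary \ref{Radius} gives $R\geq c^n$. Otherwise it gives $2\sinh r\geq e^r/2\geq R^{-1/(\mu+1)}/(2C)$. Substituting this into \eqref{Volume}, we find that
\[ R^{-(n-\mu-2)/(\mu+1)}\leq\pi t\,(2C)^{n-1}. \]
Since $(\mu+1)/(n-\mu-2)=e_n\leq3$, the theorem follows.
\end{proof}

\end{document}
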